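\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\numberwithin{equation}{section}

\newcommand{\PH}{\mathcal{PH}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
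\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\di}{dist}
\DeclareMathOperator{\dv}{div}

\title[Generic hyperbolicity and statistical stability]{Hyperbolicity and statistical
stability of generic partially hyperbolic diffeomorphisms with one-dimensional center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $C^r$ partially hyperbolic diffeomorphisms with one-dimensional center,
$2\le r\le\infty$, and prove that on a $C^r$ open and dense set every ergodic Gibbs
$u$-state has non-zero central Lyapunov exponent. The diffeomorphisms in this set are
statistically stable, and the transitive ones are either mostly expanding or mostly
contracting. We assume no dynamical coherence, no center bunching and no regularity of
the invariant bundles.

The proof has two main ingredients. The first is a lemma by which a fixed perturbation,
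chosen at random, acts on unstable leaves like independent noise. The second is a response
formula for perturbations along the unstable direction, valid on average over the
diffeomorphism.

\medskip\noindent\textsc{R\'esum\'e.}
Pour un ouvert dense de diff\'eomorphismes partiellement hyperboliques de classe $C^r$,
$2\le r\le\infty$, \`a fibr\'e central de dimension un, l'exposant central de chaque
$u$-\'etat de Gibbs ergodique est non nul. Ces diff\'eomorphismes sont statistiquement
stables et, dans le cas transitif, tous ces exposants ont le m\^eme signe.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

This paper is concerned with the sign of the central Lyapunov exponent of a partially
hyperbolic diffeomorphism $f$ of a closed manifold $M$, with splitting
$TM=E^s\oplus E^c\oplus E^u$. The measures of interest are the \emph{physical} ones, whose
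basin
\[
B(\mu)=\Big\{x\in M:\ \frac1n\sum_{k=0}^{n-1}\delta_{f^k(x)}\to\mu\Big\}
\]
has positive volume. They are all \emph{Gibbs $u$-states}: their conditional measures on
strong unstable leaves are absolutely continuous.

One calls $f$ \emph{mostly expanding} if the central exponents of all its Gibbs $u$-states
are positive, and \emph{mostly contracting} if they are all negative. Both conditions are
open, and each gives finitely many physical measures that attract almost every orbit
\cite{BV,ABV,A,AV1}. It is also known how these measures depend on the dynamics.

\begin{Theorem}[Andersson and V\'asquez \cite{AV2}]\label{thm:AV}
If $f$ is $C^r$, $r>1$, transitive and mostly expanding, then each $g$ that is $C^r$ close
to $f$ has exactly one physical measure, and this measure is a weak* continuous function
of $g$.
\end{Theorem}

For the mostly contracting counterpart see \cite{A,DVY}. These results take the sign of
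the exponent as a hypothesis, and leave open how much of partially hyperbolic dynamics
they describe. We answer this question when the center is one-dimensional. Let $\PH^r$ be
the set of $C^r$ partially hyperbolic diffeomorphisms of $M$ with $\dim E^c=1$, where
$r\ge2$ is an integer or $\infty$. Write $\la^c(\mu)$ for the integrated central exponent
of an invariant measure $\mu$.

\begin{maintheorem}\label{thm:A}
There is a $C^r$ open and dense set $\cO\subset\PH^r$ with the following property. Each
$f\in\cO$ has a neighborhood $\cU$, a number $\theta>0$ and weak* continuous maps
$g\mapsto\mu_1(g),\dots,\mu_k(g)$ such that, for every $g\in\cU$,
\begin{enumerate}
\item $|\la^c(\mu)|\ge\theta$ for every ergodic Gibbs $u$-state $\mu$ of $g$;
\item the measures $\mu_i(g)$ are distinct, ergodic and hyperbolic, they are the physical
measures of $g$, and their basins cover Lebesgue almost all of $M$.
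\end{enumerate}
\end{maintheorem}

In particular, statistical stability is an open and dense property in $\PH^r$. For
transitive systems we obtain a dichotomy.

\begin{maintheorem}\label{thm:B}
The set $\cO$ can be chosen so that each of its transitive elements is mostly expanding or
mostly contracting. Hence these two classes together form a $C^r$ open and dense subset of
the robustly transitive elements of $\PH^r$.
\end{maintheorem}

Call an ergodic Gibbs $u$-state \emph{neutral} if its central exponent vanishes. Most of
our work goes into removing neutral states. Recall that a \emph{Gibbs $cu$-state} is an
invariant measure that has positive central exponent almost everywhere and absolutely
continuous conditional measures on Pesin unstable manifolds.

\begin{maintheorem}\label{thm:C}
Let $r<\infty$, and let $\cD$ be the set of $g\in\PH^r$ such that each ergodic Gibbs
$u$-state of $g$ either has negative central exponent or is a Gibbs $cu$-state. Then $\cD$
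is dense in $\PH^r$.
\end{maintheorem}

Neutral states are the obstacle to Palis' program \cite{P} in this setting. Hua, Yang and
Yang \cite{HYY} showed that, in their absence, finitely many basins cover almost all of
$M$; see \cite{CM} for larger centers. Crovisier, Yang and Zhang \cite{CYZ} obtained
related results, and an example with neutral states in which time averages diverge almost
everywhere. For partially hyperbolic surface endomorphisms, Tsujii \cite{T} proved generic
finiteness of physical measures without deciding whether they are hyperbolic. He expected
them to be hyperbolic, and to vary continuously, on an open and dense set
\cite[\S2]{T}. Theorem~\ref{thm:A} is that statement for diffeomorphisms. Physical measures
with nearly neutral center have also been studied near time-one maps of three-dimensional
Anosov flows \cite{TZ}.

Zero exponents have previously been removed in more special situations. Shub and Wilkinson
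\cite{SW} treated a volume preserving model, and Baraviera and Bonatti \cite{BB} volume
preserving systems in the $C^1$ topology. The $C^r$ perturbations of \cite{SVV} need some
smoothness of the bundles. For dissipative systems, Dolgopyat \cite{D} treated generic
deformations of the time-one map of a geodesic flow, and Viana and Yang \cite{VY} treated
circle center leaves under an absolute continuity assumption. In general one faces two
difficulties at once. The bundles are only H\"older, and the measure moves with the map in
a way that need not be differentiable \cite{Z}.

Our starting point is the following heuristic. A perturbation that moves points along
unstable leaves changes the unstable Jacobian but not the dynamics transverse to the
leaves. By Ruelle's formula \cite{R}, it should change $\la^c$ by a covariance, and all
these covariances should vanish only if the central derivative is a coboundary. Such a
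perturbation is not smooth. A smooth approximation also moves points a little along the
center, and for an individual map we cannot control the effect of this error. We can do so
on average over a random family of maps, by an integration by parts in the parameters, in
the manner of Bismut \cite{Bi}. An average is enough, since we argue by contradiction from
the assumption that the exponent vanishes throughout the family.

The argument runs as follows.
\begin{enumerate}
\item We add to $f$ a random sum of small bumps at a sequence of scales. The Decoupling
Lemma~\ref{lem:dec} compares the resulting deterministic map with systems that receive
fresh noise at a few times. It is modeled on Hoeffding's decomposition \cite{Ho}.
\item It follows that, almost surely, the central derivative is not a coboundary, and
averages over unstable plaques are equicontinuous. It also follows that ergodic Gibbs
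$u$-states with positive exponent are Gibbs $cu$-states; compare \cite{Kz,EPZ} in dimension
three.
\item If neutral states persist, we isolate one of them and show that averages converge to
it rapidly, outside a very small set of parameters (Section~\ref{sec:uniform}).
\item The averaged response formula then forces a coboundary, which proves
Theorem~\ref{thm:C} (Section~\ref{sec:C}).
\item A counting argument, in the spirit of \cite[\S5]{AV2} and \cite{DVY}, turns density
into openness and stability (Section~\ref{sec:main}).
\end{enumerate}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Background and notation}\label{sec:back}

\subsection{Gibbs states with non-zero exponent}

Let $d=\dim M$, $u=\dim E^u$ and $E^{cu}=E^c\oplus E^u$. A \emph{leaf} is a strong unstable
leaf. We write $J^u$, $J^{cu}$ for the Jacobians of $g\in\PH^r$ along $E^u$, $E^{cu}$, and
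$S_n$ for Birkhoff sums. The function
\[
\psi_g=\log J^{cu}-\log J^u
\]
is H\"older, depends continuously on $g$, and satisfies $\la^c(\mu)=\mu(\psi_g)$.

We use the following facts freely \cite[\S11.2]{BDV}. The Gibbs $u$-states of $g$ form a
compact convex set, which is upper semicontinuous in $g$ and contains almost all ergodic
components of its elements. Their supports are unions of leaves, and every non-empty
compact invariant union of leaves carries one of them. Ergodic Gibbs $cu$-states, and
ergodic Gibbs $u$-states with $\la^c<0$, are physical.

\begin{prop}[{\cite[Theorem C and Corollary E]{HYY}}]\label{prop:HYY}
If $g\in\PH^r$ has no neutral state, then it has finitely many physical measures and their
basins cover almost all of $M$. Each of them is an ergodic Gibbs $cu$-state or an ergodic
Gibbs $u$-state with $\la^c<0$.
\end{prop}

\begin{prop}[\cite{LY,LVY}]\label{prop:LY}
An invariant measure $\mu$ of $g\in\PH^r$ with positive central exponent almost everywhere
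is a Gibbs $cu$-state if and only if $h_\mu(g)\ge\mu(\log J^{cu})$. In that case so are
almost all its ergodic components. The entropy is upper semicontinuous in $(g,\mu)$.
\end{prop}

The next two lemmas put standard arguments from \cite{BV,ABV,DVY} in the form that we need.

\begin{lemma}\label{lem:neg}
Let $\nu$ be an ergodic Gibbs $u$-state of $g_0$ with $\la^c(\nu)<0$. There are a
hyperbolic periodic point $q$ and arbitrarily small balls $O$ centered in $\supp\nu$ such
that:
\begin{enumerate}
\item each leaf of $g_0$ through $O$ meets $B(\nu)$ in a set of positive leaf volume;
\item for $g$ near $g_0$, each leaf of $g$ through $O$ meets the stable manifold of the
continuation $q(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Center $O$ at a leafwise density point of the $\nu$-generic points of a Pesin block. Their
local stable manifolds have codimension $u$ and uniform size, and they form an absolutely
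continuous lamination. This gives (1). Katok's closing lemma \cite{Ka} gives a nearby
periodic point whose local stable manifold has the same codimension and comparable size,
and hence (2).
\end{proof}

\begin{lemma}\label{lem:pos}
Let $\theta>0$. Each $g_0\in\PH^r$ has finitely many ergodic Gibbs $cu$-states
$\nu_1,\dots,\nu_k$ with $\la^c\ge\theta$. Suppose that all ergodic Gibbs $u$-states of
$g_0$ with $\la^c>0$ are Gibbs $cu$-states. Then there are arbitrarily small balls $O_i$
centered in $\supp\nu_i$ such that, for $g$ near $g_0$, every ergodic Gibbs $cu$-state $\nu$
of $g$ with $\la^c(\nu)\ge\theta$ \emph{owns} some $O_i$. By this we mean that almost every
point of $O_i$ is in $B(\nu)$, and that $\di(g^n(x),\supp\nu)\to0$ for $x\in O_i$,
uniformly in $x$ and $g$.
\end{lemma}

\begin{proof}
Let $0<\theta'<\theta$. By Pliss' Lemma, the compact set
\[
K_g=\{x: S_n\psi_g(g^{-n}x)\ge n\theta'\text{ for all }n\ge1\}
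\]
has $\nu$-measure bounded away from zero. At a $\nu$-typical $x\in K_g$ the Pesin unstable
manifold has uniform size, lies in $\supp\nu$, and lies almost entirely in $B(\nu)$. The
local strong stable manifolds through it cover a ball $B(x,r_0)$ of uniform radius, so
almost all of this ball is in $B(\nu)$. This proves finiteness.

Now choose $\theta'$ so that no ergodic Gibbs $u$-state of $g_0$ has exponent in
$[\theta',\theta)$. As $g\to g_0$, the $\nu$-typical points of $K_g$ accumulate on a subset
of $K_{g_0}$ of positive measure for some Gibbs $u$-state of $g_0$. Such a set meets
$\bigcup\supp\nu_i$. So we may take $x$ within $r_0/4$ of some $\supp\nu_i$. Center $O_i$ at
a point whose forward orbit is dense in $\supp\nu_i$. If $O_i$ is small, then
$g^n(O_i)\subset B(x,r_0)$ for some bounded $n$.
\end{proof}

\subsection{Uniform constants}

From here to the end of Section~\ref{sec:C}, we fix a finite $r\ge5$ and $f\in\PH^r$. Take a
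smooth adapted metric \cite{G} in which the three bundles are almost orthogonal. Embed $M$
isometrically in some $\R^{d'}$, with nearest point projection $\pi$. A map
$F\in C^r(M,\R^{d'})$ near $f$ defines $g=\pi\circ F$. We regard $g$ as the point $F$ of
this linear space, so that $g+\xi$ means $\pi\circ(F+\xi)$.

Let $\cU_0$ be a small ball about $f$. The constants $C,c>0$ may change from line to line,
while $\alpha>0$ is a fixed small exponent and $\la<1$ is fixed close to $1$. The estimates
of this section hold on the ball $2\cU_0$ of twice the radius. There are forward invariant
cone fields $\cC^u\subset\cC^{cu}$ such that, for each $u$-plane $P\subset\cC^u$,
\begin{equation}\label{eq:dom}
\|(Dg|P)^{-1}\|\le\la^2,\qquad \|Dg:TM/P\to TM/DgP\|\cdot\|(Dg|P)^{-1}\|\le\la^2 .
\end{equation}
The action of $Dg^n$ on $u$-planes in $\cC^u$, and on $(u+1)$-planes in $\cC^{cu}$,
contracts at the rate $C\la^n$. Since $\dim E^c=1$, the norm of $Dg^n$ on $TM/P$ is at most
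$Ce^{S_n\psi_g}$, and $|Dg^nv|\ge ce^{S_n\psi_g}|v|$ for $v\in\cC^{cu}$.

For small $\rho>0$ let $L=L(\rho)=\lfloor c\log(1/\rho)\rfloor$, with $c$ so small that a
composition of $L$ maps has Lipschitz constant at most $\rho^{-1/4}$. Fix
$\kappa\in(0,1)$ with $\la^L\le\rho^\kappa$. Fix also a smooth non-increasing function
$\vartheta$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

\subsection{Measures on leaves}

The \emph{probe} $\fm_{x,\rho}$ is the probability measure on the local leaf of $x$ with
density proportional to $\vartheta(2|y-x|/\rho-1)$. Put $A_\rho\Psi(x)=\fm_{x,\rho}(\Psi)$.
Local leaves are uniformly $C^r$, and in the $C^1$ topology they are $\alpha$-H\"older in
$(x,g)$. Operators on functions act on measures from the right.

Let $\M(s,t)$ be the set of signed measures that are mixtures $\int\varrho_a\vol\,da$ of
compactly supported Lipschitz densities on leaves of $g$, with
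$\int\|\varrho_a\|_{L^1}da\le s$ and $\int\|\nabla\varrho_a\|_{L^1}da\le t$. For
$\nu\in\M(s,t)$ and smooth $\Phi$, mollification and a change of variables give
\begin{equation}\label{eq:leaf}
\|\nu-\nu A_\rho\|\le C\rho(s+t),\qquad
g_*(e^\Phi\nu)\in e^{\sup\Phi}\,\M(s,\la t+C_\Phi s).
\end{equation}
The norm is total variation, and $C_\Phi$ depends only on $\|\Phi\|_{C^1}$. Probes are in
$\M(1,C/\rho)$. The product formula for conditional densities shows that normalized
Lebesgue measure $\Leb$ and all Gibbs $u$-states are in $\M(1,C)$. The first inequality in
\eqref{eq:leaf} passes to weak* limits, also when $g$ varies. So an invariant limit of
positive measures in $\M(1,C)$ is a multiple of a Gibbs $u$-state.

\subsection{Unstable discs}

Let $D$ be a $u$-dimensional disc of radius $2\rho$, tangent to $\cC^u$ and of bounded
curvature. Let $\bar\nu$ be $\rho^{-u}\vol_D$, restricted to the concentric disc of radius
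$\rho$. A \emph{disc measure of size $\rho$} is a measure $\nu=\varrho\bar\nu$ with
$0\le\varrho\le C$ and $|\nabla\varrho|\le C/\rho$, where $\varrho$ is supported in that
smaller disc.

Apply any sequence of maps $g_0,g_1,\dots$ in $2\cU_0$. We write $x_{j+1}=g_j(x_j)$ for the
\emph{path} of $x_0\in D$, $D_j$ for the image of $D$, $P_j=T_{x_j}D_j$ and
$J_j=|\det Dg_j|P_j|$. The discs $D_j$ have bounded curvature and bounded distortion. Fix a
small $\eps_0$ such that, on intrinsic $2\eps_0$-balls of $D_j$, the Euclidean distance is
at least $\la$ times the intrinsic one. A \emph{$j$-ball} is the preimage in $D$ of an
intrinsic $\eps_0$-ball of $D_j$.

\begin{lemma}\label{lem:cover}
Let $a_1\le b_1\le a_2\le\dots\le b_l$, with $\la^{a_1}\le\rho$. Suppose that the
intersection of $\Sigma_i\subset D$ with any $a_i$-ball is covered by $n_i$ many
$b_i$-balls. Then
\[
\int\prod_{i=1}^l\Big(\mathbf 1_{\Sigma_i}\prod_{a_i\le j<b_i}J_j\Big)\,d\bar\nu
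\le\prod_{i=1}^l Cn_i .
\]
\end{lemma}

\begin{proof}
Cover $\supp\bar\nu$ by $a_1$-balls of total volume at most $C\rho^u$. If a $b_i$-ball $V'$
meets an $a_i$-ball $V$, bounded distortion gives
$\vol(V')\sup_{V'}\prod_{a_i\le j<b_i}J_j\le C\vol(V)$. Also, $V'$ is covered by
$a_{i+1}$-balls of total volume at most $C\vol(V')$. Apply these two facts alternately.
\end{proof}

We will combine this with the following remark. Let $i<j$, and let $x_0,y_0$ be points of
one $j$-ball with $|x_j-x_i|,|y_j-y_i|\le\eps$. If $\Delta$ is the intrinsic distance from
$x_j$ to $y_j$, then $\la\Delta\le2\eps+\la^2\Delta$. So
\begin{equation}\label{eq:return}
\Delta\le C\eps .
\end{equation}

Now let all $g_j$ equal $g$. Let $\Phi(x_0,\dots,x_m)$ be a $C^1$ function with
$|\Phi|\le C$ and $|\partial_i\Phi|\le A$, where $A\ge1$. A \emph{kick at time $j$} is a
vector field $K$ along $D_j$, and $\nabla K$ is its derivative along $D_j$. Its
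\emph{response} is
\[
\cR_j(K)=\int\sum_{i\ge j}\partial_i\Phi\cdot Dg^{i-j}K\,d\nu .
\]
We have the following two rules, in which the integrals may be restricted to the paths in
$\supp\Phi$:
\begin{align}
|\cR_j(K)-\cR_{j+1}(Dg\,K)|&\le CA\int|K|\,d\bar\nu,\label{eq:K1}\\
|\cR_j(K)|&\le C\int\big((A+\rho^{-1})|K|+|\nabla K|\big)\,d\bar\nu
\qquad\text{if }K\in P_j .\label{eq:K2}
\end{align}
The first is immediate. For the second, adding the terms with $i<j$ changes the integrand
by $O(A|K|)$. It then becomes the derivative of $\Phi$ along $K$ on $D_j$, and we integrate
by parts.

\begin{lemma}\label{lem:shadow}
Suppose that $\Phi$ vanishes on every path with $\max_{j\le m}e^{S_j\psi_g}>Q$. Then
\[
|\fm_{x,\rho}(\Phi)-\fm_{y,\rho}(\Phi)|\le CmAQ\rho^{-1}|x-y|^\alpha .
\]
\end{lemma}

\begin{proof}
Put $\eps=|x-y|^\alpha$, which we may assume small. The two probes come from densities on a
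Euclidean ball that differ by $C\eps/\rho$ in $L^1$, through parametrizations at $C^1$
distance $C\eps$. Interpolate the parametrizations linearly and project by $\pi$. The
derivative of the integral of $\Phi$ along this family is $\cR_0(K)$, with
$|K|+|\nabla K|\le C\eps$.

Write $K=N_0+K_0$ and $Dg\,N_j=N_{j+1}+K_{j+1}$, where $N_j\perp P_j$ and $K_j\in P_j$. Then
$|N_j|\le C\eps e^{S_j\psi_g}$, and \eqref{eq:dom} gives
$|\nabla N_{j+1}|\le\la|\nabla N_j|+C|N_j|$. So on $\supp\Phi$ all these fields and their
derivatives are $O(Q\eps)$. Apply \eqref{eq:K1} to each $N_j$ and \eqref{eq:K2} to each
$K_j$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Deterministic perturbations that act like noise}\label{sec:noise}

\subsection{Random bumps}

For each small $\rho$ fix a smooth partition of unity $(b_c)$ on $M$, with
$O(\rho^{-d})$ \emph{cells} $\supp b_c\subset B(z_c,\rho)$ of bounded overlap and with
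$\|b_c\|_{C^k}\le C_k\rho^{-k}$. Put
\[
\zeta_\rho(x)=\rho^{r+2}\sum_c b_c(x)\Big(a_c+a_c'\,\frac{x-z_c}{\rho}\Big),
\qquad a_c\in\R^{d'},\quad a_c'\in\R^{d'\times d'} .
\]
All the entries are independent, with density proportional to $e^{-1/(1-t^2)}$ on $(-1,1)$.
The logarithmic derivative of this density has finite variance, and
$\|\zeta_\rho\|_{C^r}\le C\rho$. Conditioning on all cells but one for which
$b_c(x)\ge1/C$, we see that:
\begin{itemize}
\item[(N1)] the pair $(\zeta_\rho(x),D\zeta_\rho(x))$ has a density bounded by $\rho^{-C}$;
\item[(N2)] for $F\in2\cU_0$, the laws of $(F+\zeta_\rho)(x)$ and $(F+\zeta_\rho)(y)$ differ
by at most $C\rho^{-r-2}|x-y|$ in total variation.
\end{itemize}

Let $\rho_j=e^{-2^j}$, and let $\zeta$ be the sum of independent $\zeta_{\rho_j}$ over all
large $j$. As in \cite{HSY}, call $\cN\subset\cU_0$ \emph{negligible} if
$\Prob(F+\zeta\in\cN)=0$ for every $F$. The phrase \emph{almost every $g$} refers to this
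notion. Countable unions of negligible sets are negligible, and non-empty open sets are
not. If $\cN$ is negligible and $\xi$ is any random perturbation, Fubini's theorem gives
$\Prob(g+\xi\in\cN)=0$ for almost every $g$. The sets to which we apply this lie in the
$\sigma$-algebra generated by the analytic sets, so they are universally measurable.

\subsection{The Decoupling Lemma}

Let $k_i=i\lceil C_1\log(1/\rho)\rceil$, with $C_1$ fixed so that $k_1\ge L$ and
$\la^{k_1}\le\rho$. Let $\zeta^0,\dots,\zeta^p$ be independent copies of $\zeta_\rho$. Fix
$F$ such that $g=F+\zeta^0$ always lies in $2\cU_0$.

For $I\subset\{1,\dots,p\}$, an \emph{$I$-path} uses the map $F+\zeta^i$ at time $k_i$ for
each $i\in I$, and uses $g$ at all other times. So $\emptyset$-paths are orbits of $g$. An
\emph{observable} $\Phi$ is a function of the points $x_0,\dots,x_m$ and of the
derivatives, at these points, of the maps used. Let $\langle\Phi\rangle_{I,\nu}$ be its mean
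over $I$-paths, where $x_0$ has law $\nu$ and $\zeta^0$ is kept fixed.

\begin{lemma}[Decoupling Lemma]\label{lem:dec}
Given $\beta'>0$ there is $p$ such that the following holds for all small $\rho$. Let
$k_p<m\le\log^2(1/\rho)$. Let $(\Phi_n)$ be a family of at most $\rho^{-\beta'}$ observables
with $\sum|\Phi_n|\le1$. Suppose that, along any sequence of maps, they are
$\exp(\log^3(1/\rho))$-Lipschitz in $x_0$. Then, outside a set of $\zeta^0$ of probability
$\exp(-\rho^{-\kappa/5})$, every probe $\nu=\fm_{x,\rho}$ of $g$ satisfies
\[
\sum_n\Big|\sum_I(-1)^{|I|}\langle\Phi_n\rangle_{I,\nu}\Big|\le\rho^{\kappa/2}.
\]
\end{lemma}

\begin{proof}
First let $\nu$ be a fixed disc probability of size $\rho$. Apply Lemma~\ref{lem:cover} on
time intervals of length $L$, on which $\prod J_j\ge\rho^{-\kappa}$. If each $V_i$ is a
union of $N$ balls of radius $4\rho$, we get, for any sequence of maps and any
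$I'\subset\{1,\dots,p\}$,
\begin{equation}\label{eq:hit}
\nu(x_{k_i}\in V_i\text{ for all }i\in I')\le(CN\rho^\kappa)^{|I'|}.
\end{equation}
Call a path \emph{private} if each $x_{k_i}$ is farther than $4\rho$ from all its other
points. By Lemma~\ref{lem:cover} and \eqref{eq:return}, the paths that are not private have
measure at most $Cpm\rho^\kappa$. Discarding them changes the sum in the statement by
$o(\rho^{\kappa/2})$. So consider
\[
\Delta_n=\sum_I(-1)^{|I|}\langle\Phi_n\mathbf 1_{\rm private}\rangle_{I,\nu}.
\]

Let $s=\lfloor\rho^{-\kappa/4}\rfloor$. Expand $\E\Delta_n^{2s}$ as a signed integral over
$2s$ paths $x^a$. They share $\zeta^0$, and each has its own starting point, its own set
$I_a$ and its own copies $\zeta^{a,i}$. Call a pair $(a,i)$ \emph{free} if $x^a_{k_i}$ is
farther than $4\rho$ from all the other paths.

Suppose that all paths are private and that some pair is free, and take the first free
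pair $(a,i)$. In the cells with $|z_c-x^a_{k_i}|\le\rho$, exchange the coefficients of
$\zeta^0$ and $\zeta^{a,i}$. Then add $i$ to $I_a$ or remove it. These cells contain no
other point of any path, and the map used near $x^a_{k_i}$ is the same as before. So all
paths and their derivatives are unchanged, while the sign is reversed. This operation is an
involution. It preserves the measure, since it is piecewise a permutation of identically
distributed independent coordinates. Hence only configurations with no free pair contribute.

In such a configuration, assign to each pair $(a,i)$ another path that comes within $4\rho$
of $x^a_{k_i}$. A random choice shows that there is a set $\mathcal A$ of paths such that at
least $sp/2$ pairs belong to a path in $\mathcal A$ and are assigned a path outside
$\mathcal A$. Fix $\mathcal A$, these pairs, the sets $I_a$, all the coefficients, and the
paths outside $\mathcal A$. The remaining paths are independent, and \eqref{eq:hit} applies
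to each with $N=2s(m+1)$. Summing over the finitely many choices,
\[
\E\Delta_n^{2s}\le\big(C_p(sm\rho^\kappa)^{p/4}\big)^{2s}
\le\big(\rho^{\kappa p/8}/e\big)^{2s}.
\]
Take $p$ with $\kappa p/8\ge\beta'+1$. Then $\sum_n|\Delta_n|\le\rho$ outside a set of
probability $\rho^{-\beta'}e^{-2s}$.

It remains to treat all probes at once, although they depend on $\zeta^0$. Up to an error
$C\la^N$ in $C^1$, the plaque of $x$ is obtained from a disc through $g^{-N}(x)$ by $N$
graph transforms, cutting to radius $2\rho$ at each step. This construction involves only
the point $g^{-N}(x)$ and the coefficients of $O(N)$ cells, and is $e^{CN}$-Lipschitz in
them. Take $N=C\log^4(1/\rho)$. It follows that the set of all probes, for all values of
$\zeta^0$, has an $\exp(-\log^4(1/\rho))$-net in the Wasserstein distance with at most
$\exp(C\log^8(1/\rho))$ elements. Take a union bound over the net and use the Lipschitz
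hypothesis.
\end{proof}

We apply the lemma with $\rho=\rho_j$, conditioning on the other terms of $\zeta$. Given
one family of observables for each $j$, the Borel--Cantelli Lemma shows that almost surely
the conclusion holds for all large $j$.

\subsection{Two consequences}

\begin{prop}\label{prop:cu}
For almost every $g$, each ergodic Gibbs $u$-state $\nu$ with $\la^c(\nu)>0$ is a Gibbs
$cu$-state.
\end{prop}

\begin{proof}
Fix a countable family of Lipschitz functions $\Theta$ from the space of probabilities to
$[0,1]$, rich enough that each measure has members equal to $1$ near it with arbitrarily
small support. Let $m=\log^2(1/\rho_j)$, and let $\Phi$ be the value of $\Theta$ at the
empirical measure of $x_{k_p+1},\dots,x_m$. Almost surely Lemma~\ref{lem:dec} applies for
each $\Theta$ and all large $j$.

Take $\Theta=1$ near $\nu$. By the ergodic theorem and \eqref{eq:leaf}, some probe gives
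$\Phi$ a mean greater than $1/2$. So $\langle\Phi\rangle_I\ge2^{-p-2}$ for some
$I\ne\emptyset$. By (N1), the point $x_{k_p+1}$ of an $I$-path has density at most
$\rho_j^{-C}=e^{C\sqrt m}$. Hence the points whose empirical measure of length $m'=m-k_p$
lies in $\supp\Theta$ have volume at least $e^{-C\sqrt m}$.

Given $\eps>0$, take $\supp\Theta$ small. This set of points is then covered by
$e^{m'(h_\nu(g)+\eps)}$ Bowen balls of small radius centered in it
\cite[Theorem~3.1]{PS}. Slicing by discs tangent to $\cC^{cu}$ shows that each has volume
at most $e^{-m'(\nu(\log J^{cu})-\eps)}$. So $h_\nu(g)\ge\nu(\log J^{cu})$, and
Proposition~\ref{prop:LY} applies.
\end{proof}

\begin{prop}\label{prop:cob}
For almost every $g$, there is no non-empty compact invariant union of leaves $\Lambda$ on
which $\psi_g=h-h\circ g$ with $h$ H\"older.
\end{prop}

\begin{proof}
Let $\rho=\rho_j$ and $m=\log^2(1/\rho)$. Let $\ell$ be the logarithm of the $(u+1)$-st
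largest singular value of the derivative along a path of length $m$. Apply domination to
the exterior powers of orders $u$ and $u+1$. For orbits of $g$ this gives
$\ell=S_m\psi_g(x_0)+h_0(x_0)+O(\la^m)$, where $h_0$ is a H\"older function of the
splitting. For each integer $i$ put $\tau=\rho^i$, and apply Lemma~\ref{lem:dec} to a
partition of unity at scale $\tau$ in the variables $(x_0,x_m,\ell)$.

Suppose that $\Lambda$ and $h$ exist, and extend $h$ to $M$. Let $h$ and $h_0$ be
$\alpha'$-H\"older, and put $\ell_0=h_0(x_0)+h(x_0)-h(x_m)$. Let $\Phi$ be the sum of the
elements of the partition whose supports meet $\{|\ell-\ell_0|\le\tau\}$. Then
$\langle\Phi\rangle_\emptyset=1$ for a probe in $\Lambda$, and $\Phi$ is supported in
$\{|\ell-\ell_0|\le C\tau^{\alpha'}\}$.

Let $I\ne\emptyset$, and condition on everything except the map used at one of the fresh
times. Its value at the current point determines the path, and hence $\ell_0$. Multiplying
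its derivative by $t>0$ adds $\log t$ to $\ell$. By (N1) and polar coordinates,
$\langle\Phi\rangle_I\le C\rho^{-C}\tau^{\alpha'}$, where the exponent $C$ does not depend
on $i$. For large $i$ this tends to zero as $j\to\infty$, contradicting
Lemma~\ref{lem:dec}.
\end{proof}

\subsection{Equicontinuity along weakly expanding orbits}

We now fix some constants, in this order.
\begin{itemize}
\item Take $\beta$ with $\alpha\beta\ge2r+10$ and
$k_1(1+\sup|\psi_g|)\le\frac{\alpha\beta}{60}\log(1/\rho)$ for small $\rho$.
\item Take $p$ from Lemma~\ref{lem:dec}, with $\beta'=4d\beta$.
\item Take an integer $\Gamma>\max(2pC_1,\alpha\beta)$, and put
\[
m_j=\Gamma\log(1/\rho_j)=\Gamma2^j,\qquad\delta_j=\rho_j^\beta,\qquad
\chi=\alpha\beta/(30\Gamma).
\]
\item Shrink $\cU_0$ so that some smooth $\bar\psi$ satisfies
$\psi_g\le\bar\psi\le\psi_g+\chi$ for all $g\in2\cU_0$.
\end{itemize}
Write $A_j=A_{\rho_j}$ and $\omega_j(\Psi)=\sup_{|x-y|\le\delta_j}|\Psi(x)-\Psi(y)|$. Given
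$a\in\{2,5\}$ and a smooth function $\varphi\ge0$, define
\[
\cT_m\Psi=W_m\cdot\Psi\circ g^m,\qquad
W_m=e^{-S_m\varphi}\prod_{l\le m}\vartheta(S_l\bar\psi-a\chi m).
\]
We say that $g$ satisfies $(\star_j)$ for the pair $(a,\varphi)$ if
\begin{equation}\tag{$\star_j$}
\omega_j(A_j\cT_m\Psi)\le\rho_j^{\kappa/3}
\end{equation}
whenever $m_j\le m\le3m_j$, $|\Psi|\le1$ and $\Psi$ is $2/\delta_{j+1}$-Lipschitz. It does
so \emph{strictly} if the inequality holds with the right side halved.

\begin{prop}\label{prop:star}
Fix $(a,\varphi)$. For all large $j$ and every $F$, the probability that $F+\zeta$ lies in
$\cU_0$ and does not satisfy $(\star_j)$ strictly is at most $\exp(-\rho_j^{-\kappa/6})$.
\end{prop}

\begin{proof}
Write $\rho=\rho_j$ and $\delta=\delta_j$. Apply Lemma~\ref{lem:dec} to the products of
$W_m$ with a partition of unity at scale $\delta^3$ in the variable $x_m$. Up to an error
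$\rho^{\kappa/2}+C\delta$, it expresses $A_j\cT_m\Psi(x)$ as a signed sum of the means of
$W_m\Psi(x_m)$ over $I$-paths from $\fm_{x,\rho}$, with $I\ne\emptyset$.

Let $k$ be the first fresh time of such a path. Average over the fresh copies. By (N2), the
result is a function of $x_0,\dots,x_k$ with partial derivatives $O(\rho^{-r-2})$. It
vanishes unless $e^{S_l\psi_g}\le e^{5\chi m+1}\le e\rho^{-\alpha\beta/2}$ for all $l\le k$.
By Lemma~\ref{lem:shadow}, its integrals over two probes at distance at most $\delta$ differ
by at most $Cm\rho^{\alpha\beta/2-r-3}\le\rho$.
\end{proof}

\begin{lemma}\label{lem:iter}
Suppose that $(\star_i)$ holds for $j\le i<j'$, and let $m_i\le m_i'\le3m_i$. Then for every
bounded measurable $\Psi$,
\[
\omega_j\big(A_j\cT_{m_j'}\cdots\cT_{m'_{j'-1}}\Psi\big)
\le2^{j'-j}\omega_{j'}(\Psi)+C\rho_j^{c}\|\Psi\|_\infty .
\]
\end{lemma}

\begin{proof}
Assume $|\Psi|\le1$. The function $\inf_y(\Psi(y)+2|x-y|/\delta_{i+1})$ is within
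$\omega_{i+1}(\Psi)$ of $\Psi$. So
$\omega_i(A_i\cT_{m_i'}\Psi)\le2\omega_{i+1}(\Psi)+\rho_i^{\kappa/3}$. Moreover
$\fm_{x,\rho_i}\cT_{m_i'}\in\M(1,Cm_i)$. By \eqref{eq:leaf}, inserting $A_{i+1}$ to the
right of $\cT_{m_i'}$ costs $Cm_i\rho_{i+1}$. Now use induction.
\end{proof}

\begin{prop}\label{prop:visible}
For almost every $g$ the following holds. If an open set $O$ meets the support of a neutral
state $\mu$, then $\liminf\frac1nS_n\psi_g\le2\chi$ on a subset of $O$ of positive volume.
\end{prop}

\begin{proof}
Use the pair $(2,0)$, and let $\Psi_j$ be the decreasing limit of
$\cT_{m_j}\cdots\cT_{m_{j'}}1$ as $j'\to\infty$. The inequality in the statement holds
wherever $\Psi_j>0$. Since $\mu(\bar\psi)\le\chi$, the ergodic theorem gives
$\mu(\Psi_j)\to1$. So for large $j$ we have $A_j\Psi_j(x)>3/4$ at some point $x$ of a fixed
compact subset of $O$. By Lemma~\ref{lem:iter}, $A_j\Psi_j>1/2$ on $B(x,\delta_j)$. Conclude
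by absolute continuity of the unstable foliation.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Uniform estimates near a neutral state}\label{sec:uniform}

A neutral state need not have a trapping neighborhood, so we localize with a weight. For a
smooth $\varphi\ge0$ with zero set $Z$, put
\[
\cT\Psi=e^{-\varphi}\,\Psi\circ g,\qquad\cL=\tfrac12(1+\cT),\qquad\cB=\cT\cL .
\]
The factor $\cL$ removes any periodicity. Constants may now depend on $\varphi$. Take $C_0$
large, so that $\M(1,C_0)$ is invariant under $\cT$ by \eqref{eq:leaf}. Define
\[
\|\Psi\|_w=\sup\{|\nu(\Psi)|:\nu\in\M(1,C_0)\}.
\]
Then $\cT$ does not increase $\|\cdot\|_w$. From now on $(\star_j)$ refers to the pair
$(5,\varphi)$.

\subsection{Removing the cutoff}

\begin{lemma}\label{lem:equi}
Suppose that every Gibbs $u$-state of $g_0\in\cU_0$ supported in $Z$ has $\la^c<3\chi$, and
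let $j_0$ be large. There are $C,c,\delta_*>0$ such that, if $g$ is near $g_0$ and satisfies
$(\star_j)$ for all $j\ge j_0$, then for $j_0\le j<j'$ and $k\ge m_j$,
\begin{align}
\omega_j(A_j\cT^{m_{j'}-m_j}\Psi)&\le2^{j'-j}\omega_{j'}(\Psi)+C\rho_j^c\|\Psi\|_\infty,
\label{eq:E1}\\
\omega_j(A_j\cT^k\Psi)&\le Ce^{-ck}\|\Psi\|_{C^\alpha}+C\rho_j^c\|\Psi\|_\infty .
\label{eq:E2}
\end{align}
Moreover, distinct ergodic Gibbs $u$-states of $g$ in $Z$ have supports at distance at least
$\delta_*$.
\end{lemma}

\begin{proof}
By compactness, for large $A$ the function $\Phi=\bar\psi-4\chi-A\varphi$ has negative
integral against every Gibbs $u$-state of $g_0$. Consider the probability measures that lie
in $\M(1,C_0)$ with non-negative densities. Limits of their time averages are Gibbs
$u$-states. So there is $N$ such that all of them satisfy $\nu(S_N\Phi)\le-1$, for all $g$
near $g_0$. For small $s\in(0,1/A)$ this gives $\nu(e^{sS_N\Phi})\le1$. By \eqref{eq:leaf},
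the class is preserved by $\nu\mapsto g_*(e^{s\Phi}\nu)/\nu(e^{s\Phi})$. Hence
$\nu(e^{sS_l\Phi})\le C$ for all $l$.

The class contains $g_*^{k_1}\fm_{x,\rho_j}$. Let $m_j\le m\le3m_j$. If
$S_l\bar\psi>5\chi m$ for some $l\le m$, then by the choice of $\beta$ we have $l>k_1$ and
$S_{l-k_1}(\bar\psi-4\chi)\circ g^{k_1}\ge\chi m/2$. Markov's inequality gives
\[
\|A_j(\cT^m-\cT_m)\Psi\|_\infty\le Cme^{-s\chi m/2}\|\Psi\|_\infty
\le C\rho_j^c\|\Psi\|_\infty .
\]
So the proof of Lemma~\ref{lem:iter} applies to $\cT^m$, and gives \eqref{eq:E1}. It also
gives \eqref{eq:E2}, since each $k\ge m_j$ is a sum $m_j'+\dots+m'_{j'-1}$ with
$m_i\le m_i'\le3m_i$.

Fix $j$ with $C\rho_j^c<1$ and put $\delta_*=\delta_j$. If two supports in $Z$ are closer
than $\delta_*$, take typical points of the two measures within $\delta_*$ of each other and
average \eqref{eq:E2} over $k$. This gives $|\mu(\Psi)-\mu'(\Psi)|\le\|\Psi\|_\infty$ for all
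smooth $\Psi$. So $\mu$ and $\mu'$ are not mutually singular, and they coincide.
\end{proof}

\subsection{Rapid convergence}

Given $\varphi$ and $j_0$, call $g$ \emph{good} if it satisfies $(\star_j)$ for all
$j\ge j_0$ and has a neutral state $\mu_g$ supported in $Z$. Suppose that $g_0$ is good and
that $\mu_0=\mu_{g_0}$ is its only Gibbs $u$-state in $Z$. Then
\begin{equation}\label{eq:weak}
\di(\nu\cL^n,[-1,1]\mu_0)\to0\quad\text{as }n\to\infty\text{ and }g\to g_0,
\end{equation}
in the weak* sense and uniformly in $\nu\in\M(1,C_0)$. Indeed, we may assume $\nu\ge0$.
Since $\|\cL^n(1-\cT)\|\to0$, any limit is fixed by $\cT$. It is therefore invariant and
supported in $Z$, and so it is a multiple of a Gibbs $u$-state there.

\begin{prop}\label{prop:rapid}
In this situation $\|\cB^n\psi_g\|_w\le Ce^{-c\sqrt n}$, uniformly over good $g$ near $g_0$.
\end{prop}

\begin{proof}
Let $\Psi$ be a convex combination of the functions $\cT^k\psi_g$, so that
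$\mu_g(\Psi)=0$. It suffices to prove that, for $n\ge n_0$,
\begin{equation}\label{eq:round}
\|\cB^n\Psi\|_w\le\tfrac12\|\Psi\|_w+Ce^{-cn},
\end{equation}
and to iterate over blocks of length about $\sqrt n$.

Fix a large $j$. Given $n$, choose $j'$ with $2m_{j'}\le n<4m_{j'}$ and put
$n_1=m_{j'}-m_j$. Define
\[
\Psi'=A_{j'}\cT^{n-n_1}\Psi,\qquad\Psi''=A_j\cT^{n_1}\Psi' .
\]
Since $n-n_1\ge m_{j'}$, we have $\fm_{x,\rho_{j'}}\cT^{n-n_1}\in\M(1,C_0)$. Hence
$\|\Psi''\|_\infty\le\|\Psi'\|_\infty\le\|\Psi\|_w$. By \eqref{eq:E2},
$\omega_{j'}(\Psi')\le Ce^{-cn}$. Then \eqref{eq:E1} and \eqref{eq:leaf} give
\[
\omega_j(\Psi'')+\|\cT^n\Psi-\Psi''\|_w\le C\rho_j^c\|\Psi\|_w+Ce^{-cn}.
\]
The same bound holds for $|\mu_g(\Psi'')|$, because $\mu_g(\cT^n\Psi)=0$.

Let $\nu\in\M(1,C_0)$. By \eqref{eq:weak}, and since $\mu_g\to\mu_0$, the measure
$\nu\cL^n-t\mu_g$ is weakly close to zero for some $|t|\le1$. A partition of unity at the
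fixed scale $\delta_j$ bounds its value on $\Psi''$ by
$2\omega_j(\Psi'')+o(1)\|\Psi''\|_\infty$. Altogether,
\[
|\nu(\cB^n\Psi)|\le(C\rho_j^c+o(1))\|\Psi\|_w+Ce^{-cn}.
\]
Choose first $j$, and then $n_0$ and the neighborhood of $g_0$, to get \eqref{eq:round}.
\end{proof}

\subsection{Isolating a neutral state}

Let $\eta>0$ be a small constant depending only on $\cU_0$, to be specified in
Section~\ref{sec:C}. For a large integer $T$ put
\[
\xi_T=\zeta_\rho+\zeta_\ell,\qquad\rho=e^{-\eta T},\quad\ell=e^{-T/\eta},
\]
where the two terms are independent.

\begin{prop}\label{prop:select}
Suppose that almost every $g$ in a non-empty open set $\cU\subset\cU_0$ has a neutral state.
Then there are $\varphi$, $j_0$ and a good $g_0\in\cU$ such that:
\begin{enumerate}
\item $g_0$ has only one Gibbs $u$-state supported in $Z$;
\item $g_0$ satisfies the conclusion of Proposition~\ref{prop:cob};
\item $\Prob(g_0+\xi_T\text{ is not good})\le\exp(-e^{cT})$ for all large $T$.
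\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: excluding large positive exponents.}
Count the ergodic Gibbs $cu$-states with $\la^c\ge3\chi$. Let $k$ be the least value of this
count that occurs on a non-negligible subset of $\cU$. Choose $g_1$ with this value that
satisfies Proposition~\ref{prop:cu}, and take balls $O_1,\dots,O_k$ from
Lemma~\ref{lem:pos}. Almost every $g$ near $g_1$ has at least $k$ such states. Each owns a
ball, and no two own the same one. So every $O_i$ is owned, and the central exponent is at
least $3\chi$ almost everywhere on it.

By Proposition~\ref{prop:visible}, all neutral states of almost every such $g$ are supported
in $Z_1=M\setminus\bigcup O_i$. Every Gibbs $u$-state of $g_1$ in $Z_1$ has $\la^c<3\chi$,
and this is an open condition. Replace $\cU$ by a small neighborhood of $g_1$.

\smallskip
\emph{Step 2: choice of $g_0$.}
Fix a countable base of balls. For each set obtained from $Z_1$ by removing finitely many of
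them, including $Z_1$ itself, fix one $\varphi$ with that zero set. Associate to $g$ the pair
consisting of the number of its ergodic Gibbs $u$-states in $Z_1$ and the number of neutral
ones among them. By Lemma~\ref{lem:equi} these are finite for almost every $g$. Let
$(l,l_0)$ be the lexicographically least pair that occurs on a non-negligible subset of
$\cU$. Then $l_0\ge1$. Choose $g_0$ with this pair, satisfying (2) and the following
conditions for each of our functions $\varphi$.
\begin{itemize}
\item[(a)] $g_0$ satisfies $(\star_j)$ strictly for all $j\ge j_0(\varphi)$.
\item[(b)] For large $T$, almost surely the pair of $g_0+\xi_T$ is at least $(l,l_0)$.
\item[(c)] For each rational $\eta_1>0$ there is $c>0$ such that, for large $T$, the map
$g_0+\xi_T$ satisfies all $(\star_j)$ with $\rho_j\le e^{-\eta_1T}$, except with probability
$\exp(-e^{cT})$.
\end{itemize}
Each condition holds for almost every $g_0$. For (c), apply Proposition~\ref{prop:star} to
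$F+\xi_T$, and then use Fubini's theorem, Markov's inequality and the Borel--Cantelli Lemma.

Passing from $g_0$ to $g_0+\xi_T$ changes the left side of $(\star_j)$ by at most
$\rho_j^{-C}e^{-\alpha\eta T}$. So if $\eta_1$ is small, (a) takes care of all $j\ge j_0$ not
covered by (c). Thus, for each $\varphi$, the map $g_0+\xi_T$ satisfies $(\star_j)$ for all
$j\ge j_0(\varphi)$, except with probability $\exp(-e^{cT})$.

\smallskip
\emph{Step 3: choice of $Z$.}
Let $\mu_1,\dots,\mu_l$ be the ergodic Gibbs $u$-states of $g_0$ in $Z_1$, with $\mu_1$
neutral. Take $\delta_*$ from Lemma~\ref{lem:equi} for $Z_1$. Choose balls $V_i$ from the
base, of diameter less than $\delta_*$, with $V_i$ meeting $\supp\mu_i$.

Consider $g=g_0+\xi_T$ outside the exceptional event. By upper semicontinuity, each ergodic
Gibbs $u$-state of $g$ in $Z_1$ charges some $V_i$. By Lemma~\ref{lem:equi}, no two charge
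the same $V_i$. So by (b) there are exactly $l$ of them, and each charges exactly one ball.
The one that charges $V_i$ is then close to $\mu_i$, so it can be neutral only if $\mu_i$ is.
By (b) again, it is neutral whenever $\mu_i$ is. The set
$Z=Z_1\setminus\bigcup_{i\ge2}V_i$ therefore has the required properties.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{thm:C}}\label{sec:C}

Smooth diffeomorphisms are dense, so it is enough to treat $r\ge5$. Suppose that a
neighborhood of $f$ misses $\cD$. By Proposition~\ref{prop:cu}, almost every $g$ near $f$ has
a neutral state. Take $\varphi$ and $g_0=\pi\circ F_0$ from Proposition~\ref{prop:select},
and let $\mu_0$ be the Gibbs $u$-state of $g_0$ in $Z$. We shall contradict
Proposition~\ref{prop:cob} on $\Lambda=\supp\mu_0$.

By Proposition~\ref{prop:rapid}, the following series, formed with the map $g_0$, converges
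uniformly on $\M(1,C_0)$:
\[
H(\nu)=\sum_{l\ge0}\nu\big((1+\tfrac12\cT)\cB^l\psi_{g_0}\big).
\]
Since $1-\cB=(1-\cT)(1+\frac12\cT)$, it satisfies
\begin{equation}\label{eq:poisson}
H(\nu)-H(\nu\cT)=\nu(\psi_{g_0}).
\end{equation}
Let $Y$ be a smooth vector field and $Y^u$ its orthogonal projection on $E^u$. For $g$ near
$g_0$ define, on the leaf of any point $x$,
\[
\gamma_g=\frac{\dv(\varrho\,Y^u)}{\varrho},\qquad
\varrho(y)=\prod_{i\ge1}\frac{(e^\varphi J^u)(g^{-i}x)}{(e^\varphi J^u)(g^{-i}y)} .
\]
The divergence is taken along the leaf. The function $\gamma_g$ does not depend on $x$, is
uniformly Lipschitz along leaves, and is continuous in the point and in $g$. On $\Lambda$,
the function $\gamma=\gamma_{g_0}$ is the divergence of $Y^u$ with respect to the
conditional measures of $\mu_0$. The main step is the following estimate.

\begin{prop}\label{prop:key}
We have $|H(\gamma\mu_0)|\le C\mu_0(|Y|)$, with $C$ independent of $Y$.
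\end{prop}

\subsection{A derivative that vanishes on average}

Let $T\to\infty$, and put $n=T^3$, $F=F_0+\zeta_\rho+\zeta_\ell$ and $g=\pi\circ F$. Write
$\Leb$ as a finite sum of smooth measures, each supported in a chart foliated by parallel
discs tangent to $\cC^u$. It becomes a mixture of disc measures of a fixed size. We use the
notation of Section~\ref{sec:back} and integrate over the mixture without further mention.

In each chart choose a smooth field of $(u+1)$-planes $Q_0\supset P_0$ in $\cC^{cu}$. Put
$Q_j=Dg^jQ_0$ and
\[
t_{j+1}=\log|\det Dg|Q_j|-\log|\det Dg|P_j|=\psi_g(x_j)+O(\la^j).
\]
Expand $\cB^n=\sum_{k=n}^{2n}w_k\cT^k$, and define
\[
\Phi=\sum_kw_k\,e^{-S_k\varphi}\,t_{k+1},\qquad
a(F)=\int\Phi\,d\Leb=\Leb(\cB^n\psi_g)+O(\la^n).
\]
Unlike the exponent itself, $a$ is differentiable in $F$. By Propositions~\ref{prop:rapid}
and~\ref{prop:select}, $\E\,a^2\le Ce^{-cT^{3/2}}$.

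Fix a smooth field $E^0$ of $u$-planes in $\cC^u$. Let $X_g$ be the orthogonal projection of
$Y$ on $E^T=g^T_*E^0$. Put $\tilde F=F_0+\zeta_\rho$ and $\tilde g=\pi\circ\tilde F$, and
define $\tilde\Xi(x)\in T_{\tilde g(x)}M$ by
\[
D\pi(\tilde F(x))\,\tilde\Xi(x)=X_{\tilde g}(\tilde g(x)).
\]
Then $\|\tilde\Xi\|_{C^2}\le e^{CT}$. Let $\Xi$ be obtained by gluing the affine Taylor
polynomials of $\tilde\Xi$ with the partition of unity at scale $\ell$. Moving $F$ in the
direction $\Xi$ amounts, to first order, to composing $g$ with the flow of the field $X$
defined by $X\circ g=D\pi(F)\,\Xi$. If $\eta$ is small, then
\begin{equation}\label{eq:X}
\|X-X_g\|_{C^1}\le e^{CT}\ell\le\min(\la^T,\rho).
\end{equation}

The direction $\Xi$ depends only on $\zeta_\rho$. It lies in the coefficient space of
$\zeta_\ell$, where it has $e^{O(T)}$ coordinates of size $e^{O(T)}$. Integrating by parts
in these coefficients,
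\begin{equation}\label{eq:zero}
|\E\,\partial_\Xi a|\le e^{O(T)}(\E\,a^2)^{1/2}\to0 .
\end{equation}

\subsection{The response formula}

We now compute $\partial_\Xi a$ directly. It is the sum over $j$ of the responses to the kick
that the flow of $X$ gives to the state $(x_j,P_j,Q_j,t_j)$. Use the Levi-Civita connection
to split a kick into a horizontal part, which moves $x_j$, and a vertical part. Since planes
are contracted, a vertical kick $V$ at time $j$ changes the $k$-th term of $\Phi$ by
\begin{equation}\label{eq:vert}
O\big(w_k\la^{k-j}e^{-S_k\varphi}|V|\big)\quad\text{if }k\ge j-1,
\end{equation}
and does not change the other terms. Hence \eqref{eq:K1} and \eqref{eq:K2} remain true for
horizontal kicks, with bounded $A$ and with discs of fixed size.

For $j>T$ let $K_j$ be the orthogonal projection of $Y(x_j)$ on $P_j$, and put
$R_j=X(x_j)-K_j$. Both $E^T$ and $P_j$ are images under $Dg^T$ of $C^1$ bounded plane fields
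along $D_{j-T}$. So by \eqref{eq:X},
\begin{equation}\label{eq:R}
|R_j|+|\nabla R_j|\le C_Y\la^T .
\end{equation}

\begin{lemma}\label{lem:response}
Let $\fs=\Leb(\cB^n1)$. Uniformly over good $g$, as $T\to\infty$, we have $\fs\ge c$ and
\[
\Big|\partial_\Xi a+\fs\,H(\gamma\mu_0)-\sum_{j>T}\cR_j(R_j)\Big|\le C\fs\,\mu_0(|Y|)+o(1),
\]
with $C$ independent of $Y$.
\end{lemma}

\begin{proof}
We have $A_j\cT^k1=1$ on $\supp\mu_g$. By \eqref{eq:E2}, for a fixed large $j$ and all large
$k$, this function exceeds $1/2$ on a ball of radius $\delta_j$. Since
$\Leb A_j\le C\Leb$, it follows that $\fs\ge c$.

\smallskip
\emph{Times $j\le T$.}
Regard $P_j,Q_j,t_j$ as fields on the image of a chart. Up to a vertical kick of size
$e^{CT}$, the kick moves along $X$ following these fields. By \eqref{eq:vert} the vertical
kick is negligible. For the rest, integrate by parts on $M$. We obtain the integral of
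$\cL^j\cB^{n-j}\psi_g+O(\la^n)$ against a density of $C^1$ norm $e^{CT}$. This is
$O(e^{CT-c\sqrt n})$ by Proposition~\ref{prop:rapid}.

\smallskip
\emph{Splitting the kick at times $j>T$.}
Let $\hat K_j$ be the derivative of the state along $D_j$ in the direction $K_j$. Write the
kick as the sum of $\hat K_j$, the horizontal kick $R_j$, and a vertical kick $V_j$. We
claim that
\begin{equation}\label{eq:V}
|V_j|\le C|Y(x_j)|+C_Y\la^T .
\end{equation}
The vertical part of $\hat K_j$ is $O(|Y(x_j)|)$. The vertical part of the full kick
consists of $\nabla X|P_j$ modulo $P_j$, of $\nabla X|Q_j$ modulo $Q_j$, and of
$\langle\nabla_eX,e\rangle$, where $e\in Q_j$ is a unit normal to $P_j$. By \eqref{eq:X} we
may replace $X$ by $X_g=\Pi Y$, where $\Pi$ is the projection on $E^T$.

The term $\Pi\nabla Y$ takes values in $E^T$, which is $C\la^T$-close to $P_j$. So it
contributes $C_Y\la^T$ to each of the three expressions. For the term $(\nabla\Pi)Y$, let
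$v\in Q_j$. The vector $Dg^{-i}v$ lies in $\cC^{cu}$ for $i\le T$, so its length is at most
$Ce^{-S_i\psi_g(x_{j-i})}|v|$. The action of $Dg^i$ on $u$-planes at $x_{j-i}$ has derivative
at most $C\la^ie^{S_i\psi_g(x_{j-i})}$. By the chain rule,
$|\nabla_v\Pi|\le C\sum_i\la^i|v|\le C|v|$. This proves \eqref{eq:V}.

By \eqref{eq:vert} and \eqref{eq:weak}, the kicks $V_j$ together contribute at most
\[
C\sum_{i\ge-1}\la^i\Leb\big(\cB^n(|Y|\circ g^{-i})\big)+o(1)\le C\fs\,\mu_0(|Y|)+o(1).
\]
The same bound covers the effect of $\hat K_j$ on the term $k=j-1$.

\smallskip
\emph{The tangential kicks.}
For $k\ge j$, integrate by parts on $D_j$ against the image of $e^{-S_j\varphi}\nu$. The
$2$-jets of $D_j$ approach those of the leaves exponentially fast. So the divergence of
$K_j$ with respect to this measure is $\gamma_g$, up to an error $O(\la^j)$ in $L^1$. The
effect of $\hat K_j$ on the $k$-th term is therefore
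\[
-w_k\Leb\big(\cT^j(\gamma_g\cT^{k-j}\psi_g)\big)+O(w_k\la^j).
\]
Including the values $1\le j\le T$ in the sum of the main terms changes it by $o(1)$, by
Proposition~\ref{prop:rapid}. Put $\dot\cT\Psi=\cT(\gamma_g\Psi)$ and
$\dot\cB=\frac12(\dot\cT+\dot\cT\cT+\cT\dot\cT)$. By the Leibniz rule, the sum over $j$ and
$k$ is
\[
-\sum_{l=0}^{n-1}\Leb\big(\cB^{n-1-l}\dot\cB\,\cB^l\psi_g\big)+o(1).
\]
Multiplication by $\gamma_g$ is bounded in $\|\cdot\|_w$, so the $l$-th term is
$O(e^{-c\sqrt l})$. For fixed $l$, \eqref{eq:weak} shows that it equals
$\fs\,\mu_0(\dot\cB\cB^l\psi_{g_0})+o(1)$, where the operators are now those of $g_0$.
Finally, $\mu_0\cT=\mu_0$ gives $\mu_0\dot\cB=(\gamma\mu_0)(1+\frac12\cT)$. So the sum is
$-\fs H(\gamma\mu_0)+o(1)$.
\end{proof}

\subsection{Absorbing the central error}

The kicks $R_j$ are small, but the center may amplify them by $e^{Cn}$. We cancel each of
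them against a change of $\zeta_\rho$, as soon as the path reaches a place where it has not
been before.

\begin{lemma}\label{lem:absorb}
If $\eta$ is small enough, then $\E\sum_{j>T}\cR_j(R_j)\to0$.
\end{lemma}

\begin{proof}
Put
\[
\sigma_j=\prod_{i<j}\Big(1-\vartheta\Big(\frac{|x_j-x_i|}{\sqrt\rho}-1\Big)\Big),\qquad
G(x,y)=\frac{\sum_cb_c(x)b_c(y)}{\sum_cb_c(x)^2},
\]
using the cells at scale $\rho$. Then $G(x,x)=1$, $|G|+\rho|\nabla G|\le C$, and $G(x,y)=0$
if $|x-y|>2\rho$. Call a time $j$ \emph{old} if $x_j$ is within $2\sqrt\rho$ of an earlier
point of the path. At all other times $\sigma_j=1$.

Set $N_j=0$ for $j\le T$. For $j\ge T$ define $v_j\in\R^{d'}$, $N_{j+1}\perp P_{j+1}$ and
$K'_{j+1}\in P_{j+1}$ inductively by
\begin{align*}
v_j&=\sigma_j\,DF(x_j)N_j,\qquad U_{j+1}=D\pi(F(x_j))\sum_{T\le i\le j}G(x_i,x_j)\,v_i,\\
N_{j+1}+K'_{j+1}&=R_{j+1}+Dg\,N_j-U_{j+1}.
\end{align*}
The term $i=j$ of $U_{j+1}$ equals $\sigma_jDg\,N_j$. Put
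$y_j=|N_j|+(\rho/n)|\nabla N_j|$. We claim that, for all values of the coefficients,
\begin{equation}\label{eq:y}
\int y_j\,d\bar\nu\le C_Y\,n^4\la^T\qquad(j\le2n+1).
\end{equation}

\smallskip
\emph{Proof of \eqref{eq:y}.}
Differentiate the recursion along the disc. By \eqref{eq:dom} and \eqref{eq:R}, for large $T$,
\[
y_{j+1}\le C_Y\la^T+\mathbf 1_{\{j\text{ old}\}}\,\la J_j\,y_j
+C\sum_{i<j}\mathbf 1_{\{\sigma_i>0,\ |x_i-x_j|\le2\rho\}}\,y_i .
\]
Expand this inequality. Each resulting term is indexed by successive disjoint intervals
$I_0,\dots,I_l$ of old times, of which $I_0$ may be empty. Here $I_1,\dots,I_l$ begin at the
times $j$ where the last sum is used. The term is at most
\[
C_Y\la^T\,C^l\prod_{j\in I_0\cup\dots\cup I_l}\la J_j .
\]
For $0<k<l$, the interval $I_k$ begins with a return to distance $2\rho$ and is followed by a
time $i$ with $\sigma_i>0$. After such a return, $\sigma$ vanishes for $L=L(\rho)$ steps. So
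$|I_k|\ge L$.

Consider the points for which all times in an interval $[a,b)$ are old. At each of the times
$a,a+L,a+2L,\dots$ in $[a,b)$, specify an earlier time to which the path returns. There are
at most $(3n)^{1+(b-a)/L}$ choices. By \eqref{eq:return}, two points of an $a$-ball with the
same choices are $C\sqrt\rho$-close at time $a$. They are then $\eps_0$-close until time
$a+L$, where \eqref{eq:return} applies again, and so on. Thus they lie in one $b$-ball.

We have $L\ge c\eta T$, which is much larger than $\log n$. So Lemma~\ref{lem:cover} bounds
the integral of our term by $C_Y\la^T\prod_kCn\la^{|I_k|/2}$. The sum of one factor over all
intervals is at most $Cn^2$. Over intervals of length at least $L$ it is at most
$Cn^2\la^{L/2}\le1/2$. Summing over $l$ gives \eqref{eq:y}.

\smallskip
\emph{Reduction to the kicks $U_j$.}
Apply $\cR_{j+1}$ to the recursion and sum over $j$. The terms with $N_j$ telescope by
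\eqref{eq:K1}, and those with $K_j'$ are bounded by \eqref{eq:K2}. By \eqref{eq:y},
\[
\sum_j\cR_j(R_j)=\sum_j\cR_j(U_j)+O(n^C\rho^{-1}\la^T).
\]
For fixed $x_0$, consider the direction $\omega$ in the coefficient space of $\zeta_\rho$
whose component along $a_c$ is
\[
\omega_c=\rho^{-r-2}\sum_j\frac{b_c(x_j)}{\sum_{c'}b_{c'}(x_j)^2}\,v_j .
\]
It moves $F$ by $\sum_iG(x_i,\cdot)v_i$. The $i$-th term vanishes near the earlier points of
the path, because of the factor $\sigma_i$. So $\omega$ produces exactly the horizontal kicks
$U_j$, together with vertical kicks of size $O(\rho^{-1}\sum|N_i|)$. It remains to estimate
$\int\E\,\partial_\omega\Phi\,d\Leb$.

\smallskip
\emph{Integration by parts.}
Consider the derivative in $a_c$ of the $j$-th term of $\omega_c$. Where
$b_c(x_j)\sigma_j=0$ it vanishes, since this factor is non-negative and $C^1$. Elsewhere the
cell $c$ is at distance at least $\sqrt\rho/2$ from $x_0,\dots,x_{j-1}$. Then $x_j$,
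$\sigma_j$ and $N_j$ are locally independent of $a_c$. Indeed, $R_i$ involves $\zeta_\rho$
only within distance $e^{CT}\ell\le\rho$ of $x_0,\dots,x_{i-1}$, because $E^T$ is defined by
the past. Only $DF(x_j)$ depends on $a_c$, and so $|\dv\omega|\le C\rho^{-1}\sum|N_j|$.

Now integrate by parts in the $O(\rho^{-d})$ coefficients $a_c$, and use $|\Phi|\le C$ and
\eqref{eq:y}:
\[
\Big|\int\E\,\partial_\omega\Phi\,d\Leb\Big|\le C_Y\,n^C\rho^{-r-d-2}\la^T .
\]
This tends to zero if $\eta(r+d+2)<\log(1/\la)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
All the quantities in Lemma~\ref{lem:response} are at most $e^{Cn}$, and $g$ fails to be
good with probability at most $\exp(-e^{cT})$. So we may take expectations in that lemma.
Use \eqref{eq:zero} and Lemma~\ref{lem:absorb}, divide by $\E\fs\ge c$, and let
$T\to\infty$.
\end{proof}

\subsection{Construction of the coboundary}

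To localize Proposition~\ref{prop:key} to a single leaf, we need vector fields that are only
continuous in the transverse direction.

\begin{lemma}\label{lem:approx}
Suppose that $\Psi$ and its first two derivatives along the leaves of $g_0$ are continuous on
$M$. Then $\Psi$ is a uniform limit of smooth functions, together with these derivatives.
\end{lemma}

\begin{proof}
Choose a continuous function $\varsigma$ with
$\|Dg_0^{-1}|E^u\|<\varsigma<\min(1,\|Dg_0^{-1}|E^c\|)$, and a small $\tau_0$. Consider words
$w=(c_0,\dots,c_l)$ in which $c_j$ is a cell at scale $\tau_j$ and
$\tau_{j+1}=\varsigma(z_{c_j})\tau_j$. The functions $b_w=\prod_jb_{c_j}\circ g_0^{-j}$ form a
partition of unity. On $\supp b_w$, the first two leafwise derivatives of the $j$-th factor
are exponentially small in $j$. Hence $\sum_w(|\nabla b_w|+|\nabla^2b_w|)\le C$ along leaves,
uniformly in $l$.

The backward orbits of two points of $\supp b_w$ approach each other for $l$ steps, at a rate
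faster than the central one. By the characterization of strong unstable manifolds \cite{HPS}
and compactness, $\supp b_w$ lies within $o(1)$ of a single local leaf as $l\to\infty$.
Extend the restriction of $\Psi$ to that leaf to a function $\Psi_w$ that is constant in the
transverse directions of a smooth chart. The leafwise $2$-jet of $\Psi_w-\Psi$ is uniformly
$o(1)$ on $\supp b_w$. So the $C^2$ functions $\sum b_w\Psi_w$ converge to $\Psi$ as
required, and we mollify them.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:C}]
By Lemma~\ref{lem:approx}, Proposition~\ref{prop:key} extends to fields $Y$ tangent to $E^u$
with continuous leafwise $2$-jets. In a foliated box write
$\mu_0=\int\varrho_s\vol\,d\hat\mu(s)$, where $s$ labels the plaques. Let $Y_0$ be a $C^2$
field with compact support in a plaque $s_0\subset\Lambda$, and extend it continuously to the
nearby plaques. Take $Y=b(s)\varrho_s^{-1}Y_0$, where the probability measures $b\hat\mu$
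concentrate at $s_0$. The series defining $H$ converges uniformly, so in the limit
\[
|H(\dv Y_0\,\vol)|\le C\int|Y_0|\,d\vol .
\]
Thus on each leaf in $\Lambda$ the distribution $H$ is a function $h$, with a uniform
Lipschitz constant. Since $\varphi=0$ on $\Lambda$, equation \eqref{eq:poisson} says that
$h-h\circ g_0=\psi_{g_0}$ there.

It remains to see that $h$ is H\"older on $\Lambda$. We have
$|h(x)-H(\fm_{x,\rho_j})|\le C\rho_j$. Compare the series for $H(\fm_{x,\rho_j})$ and
$H(\fm_{y,\rho_j})$ when $|x-y|\le\delta_j$.
\begin{itemize}
\item The terms with $l>\log^3(1/\rho_j)$ sum to $O(\rho_j)$, by
Proposition~\ref{prop:rapid}.
\item The other terms with $l\ge m_j$ differ by $O(\rho_j^c)$ each, by \eqref{eq:E2}.
\item The terms with $l<m_j$ differ by at most $\rho_j^{-C}|x-y|^{\alpha^2}$, by H\"older
continuity of $\psi_{g_0}$ and of the leaves.
\end{itemize}
Hence there is $C'$ such that $|x-y|\le\rho_j^{C'}$ implies $|h(x)-h(y)|\le C\rho_j^{c}$.
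Since $\rho_{j+1}=\rho_j^2$, the function $h$ is H\"older. This contradicts item (2) of
Proposition~\ref{prop:select}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of the main theorems}\label{sec:main}

Density does not at once give openness, because a perturbation could merge states of
opposite signs into a neutral one. We prevent this by minimizing the number of states.

\begin{lemma}\label{lem:disjoint}
Each $g\in\cD$ has finitely many ergodic Gibbs $u$-states, and their supports are disjoint.
\end{lemma}

\begin{proof}
All these states are physical. Each state $\nu$ has a ball that meets its support and the
support of no other state. If $\la^c(\nu)<0$, this follows from Lemma~\ref{lem:neg}(1). If
$\la^c(\nu)>0$, take a ball centered in $\supp\nu$ that lies almost entirely in $B(\nu)$. If
another physical measure charged it, the two basins would meet.

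A non-empty intersection of two supports carries an ergodic Gibbs $u$-state, and so does a
Hausdorff limit of distinct supports. In either case, the ball of that state would meet more
than one support.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}

First let $r<\infty$. In a given non-empty open set, choose $g_0\in\cD$ with the least number
of ergodic Gibbs $u$-states, and call them $\nu_1,\dots,\nu_k$. We show that a neighborhood of
$g_0$ has the required properties, and let $\cO$ be the union of all these neighborhoods.

Split the indices into $I^+$ and $I^-$ according to the sign of the exponent, and put
$\theta=\frac12\min|\la^c(\nu_i)|$. Take balls $O_i$ from Lemma~\ref{lem:pos} for $i\in I^+$.
Take balls $O_i$ and periodic points $q_i$ from Lemma~\ref{lem:neg} for $i\in I^-$. Let $O_i'$
be the concentric ball of half the radius. For $g$ near $g_0$, each Gibbs $u$-state $\mu$ of
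$g$ is close to a convex combination of those $\nu_i$ for which $\mu(O_i')>0$.

\smallskip
\emph{The balls do not communicate.}
Let $g\in\cD$ be near $g_0$. Each ergodic Gibbs $u$-state of $g$ either charges some $O_i$
with $i\in I^-$, or has $\la^c\ge\theta$ and owns some $O_i$ with $i\in I^+$. In the first
case its support contains $q_i(g)$. By Lemma~\ref{lem:disjoint} and the disjointness of
basins, no index serves two states. By minimality there are exactly $k$ states, one for each
index. The support of the state with index $i$ misses $O_j$ for $j\ne i$. For $j\in I^-$ it
would otherwise contain $q_j(g)$, and for $j\in I^+$ two basins would meet. So there is $N$,
independent of $g$, such that for all $j\ne i$:
\begin{itemize}
\item[(a)] if $i\in I^+$ and $n\ge N$, then $g^n(O_i)\cap O_j'=\emptyset$;
\item[(b)] if $i\in I^-$, then the leaves through the orbit of $q_i(g)$ miss $O_j'$.
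\end{itemize}
The failure of (a) or (b) is an open condition. By Theorem~\ref{thm:C}, both therefore hold
for \emph{every} $g$ near $g_0$.

\smallskip
\emph{Hyperbolicity.}
Let $\mu$ be an ergodic Gibbs $u$-state of such a map $g$. If it charges $O_i$ for some
$i\in I^+$, then by (a) it charges no other $O_j'$, and so it is close to $\nu_i$. Otherwise
it is close to a convex combination of the $\nu_i$ with $i\in I^-$. In both cases
$|\la^c(\mu)|\ge\theta$. This proves (1), and Proposition~\ref{prop:HYY} applies to $g$.

\smallskip
\emph{Counting the physical measures.}
Let $i\in I^+$. Take a physical measure $\mu_i(g)$ whose basin meets $O_i$. By (a) it charges
no $O_j'$ with $j\ne i$, so it is close to $\nu_i$ and is a Gibbs $cu$-state. It owns some
ball, which by (a) must be $O_i$. Every ergodic Gibbs $cu$-state owns one of these balls, and
so it is one of these measures.

Let $i\in I^-$. Take an ergodic Gibbs $u$-state $\mu_i(g)$ on the closure of the leaves in
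(b). It charges no $O_j'$ with $j\ne i$, so it is close to $\nu_i$ and is physical. Now let
$\mu$ be any ergodic Gibbs $u$-state with $\la^c(\mu)\le-\theta$. By Pliss' Lemma, the points
with $S_n\psi_g\le-n\theta/2$ for all $n$ have $\mu$-measure bounded away from zero. They have
stable manifolds of codimension $u$ and uniform size. Since $\mu$ is concentrated near
$\bigcup_{i\in I^-}\supp\nu_i$, a set of such $\mu$-generic points of positive leaf volume
lies near some $\supp\nu_i$. A $\mu_i(g)$-typical leaf passes close by. Absolute continuity of
the stable lamination gives $\mu=\mu_i(g)$.

So the physical measures of $g$ are exactly $\mu_1(g),\dots,\mu_k(g)$.

\smallskip
\emph{Continuity.}
Let $g_n\to g$ in our neighborhood and $\mu_i(g_n)\to\mu$. Then $\mu$ is a Gibbs $u$-state
that charges no $O_j'$ with $j\ne i$. So almost all its ergodic components are close to
$\nu_i$. If $i\in I^-$, they are physical. If $i\in I^+$, they are Gibbs $cu$-states by
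Proposition~\ref{prop:LY}, and again physical. In both cases they equal $\mu_i(g)$, and so
does $\mu$.

\smallskip
Finally, let $r=\infty$. Every non-empty $C^\infty$ open set contains all the smooth elements
of some non-empty $C^{r'}$ open set with $r'<\infty$. So we may take for $\cO$ the smooth
elements of the union of the sets just constructed for finite $r'$. \qed

\subsection{Proof of Theorem~\ref{thm:B}}

Let $g$ be a transitive element of one of the neighborhoods above. If $I^+$ is empty, all
ergodic Gibbs $u$-states of $g$ have negative exponent, and $g$ is mostly contracting.
Otherwise (a) and transitivity force $k=1$. All Gibbs $u$-states of $g$ are then close to
$\nu_1$, and $g$ is mostly expanding. \qed

\end{document}
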